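\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\ft{\mathfrak t}
\newcommand\fB{\mathfrak B}
\newcommand\Omb{\overline{\Omega}}
\newcommand\IC{\mathrm{IC}}
\newcommand\Fl{\mathrm{Fl}}
\newcommand\one{\mathbf 1}
\newcommand\git{/\!\!/}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\sgn{sgn}
\DeclareMathOperator\rk{rk}
\DeclareMathOperator\codim{codim}

\begin{document}

\title[The flow tree formula for reductive groups]{The flow tree formula for arbitrary reductive groups and arbitrary stability parameters}
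\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The flow tree formula of Alexandrov--Pioline and Arg\"uz--Bousseau computes the Donaldson--Thomas invariants of a quiver with potential, at a generic stability parameter, from attractor invariants. We extend it to every representation of a complex reductive group with an invariant potential, and to every stability parameter. The main new ingredient is a Kazhdan--Lusztig type formula for the intersection complex of a linear GIT quotient, valid without any symmetry assumption.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

The Donaldson--Thomas (DT) invariants of a quiver with potential are built from a representation $V$ of a product $G$ of general linear groups, an invariant polynomial $f$ on $V$, and a character $\theta$ of $G$. They are the Hodge polynomials of the vanishing cycles of $f$, with coefficients in the intersection complex of the GIT quotient $V\git_\theta G$ \cite{MR,DM}. This definition makes sense for any reductive group and any $\theta$.

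The dependence on $\theta$ is described by the flow tree formula, conjectured by Alexandrov and Pioline \cite{AP} and proved by Arg\"uz and Bousseau \cite{AB}. It requires that $(G,V)$ comes from a quiver and that $\theta$ is generic. Genericity makes the semistable stack \emph{symmetric}: the tangent space at each closed point is a self-dual representation of the stabilizer. Symmetry is what links the intersection complex to the wall-crossing formula. For other representations it can be out of reach. For example, when $GL_3$ acts on cubic forms, no $\theta$ gives a non-empty symmetric stack.

In this paper we remove both hypotheses. The result is new already for quivers, where it covers the stability parameters lying on walls.

\subsection{Background}

Let $\gamma$ be a dimension vector of a quiver with potential, and let $\langle-,-\rangle$ be the antisymmetrized adjacency form. For $\theta\in\gamma^\perp$ vanishing only on multiples of $\gamma$, one passes from the DT invariants to rational invariants by the multi-cover formula
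\begin{equation}\label{eq:multicover}
\Omb_\gamma^\theta(y,t)=\sum_{k|\gamma}\frac1k\,\frac{y-y^{-1}}{y^k-y^{-k}}\,\Omega^\theta_{\gamma/k}(y^k,t^k)\,.
\end{equation}
The attractor invariant $\Omb^*_\gamma$ is the value at a small generic perturbation of $\langle\gamma,-\rangle$. Theorem 1.1 of \cite{AB} states that
\begin{equation}\label{eq:AB}
\Omb_\gamma^\theta=\sum_{\gamma_1+\dots+\gamma_r=\gamma}\frac{F^\theta_r(\gamma_1,\dots,\gamma_r)}{|\Aut(\{\gamma_i\})|}\prod_{i=1}^r\Omb^*_{\gamma_i}\,,
\end{equation}
where the sum is over multisets and $F_r^\theta$ is a sum over binary trees. A discrete flow starting at $\theta$ selects the trees which contribute, and each vertex of such a tree gives a factor $\pm\kappa(\langle\gamma',\gamma''\rangle)$, where
\[
\kappa(x)=(-1)^x\,\frac{y^x-y^{-x}}{y-y^{-1}}\,.
\]

\subsection{Main result: the flow tree formula for reductive groups}\label{sec:main}

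Let $G$ be a connected complex reductive group, $V$ a representation and $f\in\C[V]^G$. Let $T$ be a maximal torus, $W$ the Weyl group and $\ft=X_*(T)\otimes\R$. Fix a finite $W$-stable set $\Phi$ of non-zero characters of $T$ which contains the roots and the non-zero weights of $V$.

Decompositions of $\gamma$ are replaced by \emph{flats}, that is, intersections $F\subset\ft$ of kernels of elements of $\Phi$. The smallest flat is denoted by $F_0$. A flat $F$ defines a subtorus $T_F$. We write $V^F$ for its fixed subspace, $L_F$ for its centralizer, and $W_F$ for the Weyl group of $L_F$.

Let $\theta\in(\ft/F)^*$ be $W_F$-invariant. A vector $v\in V^F$ is \emph{$\theta$-semistable} if $\theta(\lambda)\le0$ for every cocharacter $\lambda$ of $L_F$ such that $\lim_{a\to0}\lambda(a)v$ exists. It is \emph{stable} if moreover its orbit is closed in the semistable locus and its stabilizer in $L_F/T_F$ is finite. Let $M_F^\theta$ be the GIT quotient. If $w\in W$ preserves $F$ and $\theta$, the DT invariant $\Omega^\theta(F,w)$ is the trace of $w$ on the Hodge polynomial of $H^*(M_F^\theta,\phi_f\IC)$. It is zero if there is no stable vector (see \S\ref{sec:DT}).

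The \emph{attractor point} $\eta_F\in(\ft/F)^*$ is the sum of the weights of $V^F$. We fix a small generic perturbation $\omega_F\in(\ft/F)^*$ of each $\eta_F$, which need not be invariant (Definition \ref{def:flow}). The multi-cover formula is replaced by
\begin{equation}\label{eq:rational}
\Omb^\theta(F,w)=\frac1{|W_F|}\sum_{u\in wW_F}\ \sum_{\substack{F'\supset F,\ uF'=F'\\ \theta|_{F'}=0}}S_u(F,F')\,\Omega^\theta(F',u)\,.
\end{equation}
The coefficients $S_u(F,F')\in\Q(y)$ are computed from the weights of $V$, the roots and $\omega$ (Definition \ref{def:S}). They do not depend on $\theta$ or $f$, and $S_u(F,F)=1$. We set $\Omb^*(F,w)=\Omb^{\eta_F}(F,w)$, and we omit $w$ when $w=1$.

Binary trees are replaced by chains of flats. Given a chain $F_0\subset F_1\subset\dots\subset F_k$ with $\dim F_i/F_{i-1}=1$, choose a generator $\lambda_i$ of $F_i/F_{i-1}$ with $\omega_{F_{i-1}}(\lambda_i)<0$, and define the discrete attractor flow by
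\begin{equation}\label{eq:flow}
\theta_0=\theta\,,\qquad
\theta_i=\theta_{i-1}-\frac{\theta_{i-1}(\lambda_i)}{\omega_{F_{i-1}}(\lambda_i)}\,\omega_{F_{i-1}}\,.
\end{equation}
The chain is a \emph{flow from $\theta$} if $\theta_{i-1}(\lambda_i)>0$ for all $i$. Let $J(\lambda_i)$ be the number of weights of $V^{F_{i-1}}$ that are positive on $\lambda_i$, minus the number that are negative.

\begin{theorem}\label{thm:main}
For every $G$, $V$, $f$, every $W$-invariant $\theta\in(\ft/F_0)^*$, and every small generic perturbation $\omega$,
\[
\Omb^\theta(F_0)=\sum_{\substack{F_0\subset\dots\subset F_k\\ \text{\rm flow from }\theta}}\frac{|W_{F_k}|}{|W|}\ \prod_{i=1}^k\kappa(J(\lambda_i))\ \Omb^*(F_k)\,.
\]
\end{theorem}

For a quiver and generic $\theta$, the invariants \eqref{eq:rational} agree with \eqref{eq:multicover}, and Theorem \ref{thm:main} is \eqref{eq:AB} (see \S\ref{sec:quivers}). Theorem \ref{thm:twisted} extends Theorem \ref{thm:main} to all pairs $(F,w)$ and to disconnected groups. The resulting equations are triangular, so they determine every $\Omega^\theta(F,w)$ from the attractor invariants $\Omega^{\eta_F}(F,w)$. The perturbation and the poles in $y$ disappear from the solution.

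\begin{theorem}\label{thm:integral}
There are Laurent polynomials $C_w^\theta(F)\in\Z[y^{\pm1}]$, independent of $f$ and $\omega$, such that
\[
\Omega^\theta(F_0)=\frac1{|W|}\sum_{w\in W}\ \sum_{F:\,wF=F}C^\theta_w(F)\,\Omega^{\eta_F}(F,w)\,.
\]
\end{theorem}

The analogue of an acyclic quiver is a representation whose weights lie in an open half-space.

\begin{corollary}\label{cor:acyclic}
Assume that the weights of $V$ lie in an open half-space and that $f=0$. Then $\Omb^*(F,w)=0$ if $V^F\ne0$, and $\Omb^*(F,w)=|W_F|^{-1}\sum_{u\in wW_F}S_u(F,\ft)$ if $V^F=0$.
\end{corollary}

In this case the flow tree formula computes, from the weights alone, the intersection Betti numbers of every quotient $V\git_\theta G$ with a stable point. This includes the GIT moduli spaces of hypersurfaces.

Outside the quiver case, $J(\lambda)$ and $\eta_F(\lambda)$ can have opposite signs. We therefore make no positivity claim for the contributions of individual flows.

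\subsection{Structure of the proof}

We compare three classes on the GIT quotient: the class $N$ of the semistable stack, the class $B$ of the stable locus, and the intersection complex $\IC$. Wall-crossing is simple for $N$, and it leads to the flows. The difficulty is to express $N$ through $\IC$.

Counting points over finite fields, we compute the Verdier dual of $N$ in two ways. This gives a formula $\overline B=RB$ for the dual of $B$, with an explicit matrix $R$ indexed by flats. We show that the entries of $R$ are Laurent polynomials. The Kazhdan--Lusztig polynomials of $R$ then express $\IC$ in terms of $B$, and hence $N$ in terms of $\IC$ (Theorem \ref{thm:KL}).

\subsection{Related work}

\subsubsection{Tree formulas}
The flow tree formula of \cite{AP,AB} and the attractor tree formula of \cite{Moz} compute DT invariants of quivers at generic parameters. The argument of \S\ref{sec:flows} is their idea of iterating the primitive wall-crossing formula, carried over to a general hyperplane arrangement.

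\subsubsection{DT theory beyond quivers}
Flats are the special faces of intrinsic DT theory \cite{BHIK}. Motivic DT invariants of general stacks, depending on an auxiliary choice, are defined in \cite{BIK}, and the class $rN^\theta$ in \S\ref{sec:proofs} is an invariant of this kind. The link with intersection complexes was established under symmetry assumptions, in \cite{MR,DM} for quivers and in \cite{BDIKP,Hen} in general. Kirwan's algorithm \cite{Kir2} computes intersection Betti numbers without symmetry, by successive blow-ups along the strictly semistable loci. Theorem \ref{thm:KL} needs no description of these loci.

\subsubsection{Other ingredients}
Proposition \ref{prop:HN} is a version of the inversion of the Harder--Narasimhan recursion \cite{LR,Rei}. Proposition \ref{prop:closed} extends an identity of Mozgovoy and Reineke for quivers \cite{MozR}, and is related to Joyce's virtual ranks \cite{Joy}. The polynomials $g$ of \S\ref{sec:S} are equivariant Kazhdan--Lusztig--Stanley polynomials \cite{Sta,Pro}. Their role resembles the minimal modification prescription of Manschot, Pioline and Sen \cite{MPS}.

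\subsection{Plan of the paper}
The combinatorics is in \S\ref{sec:comb}, the point counts are in \S\ref{sec:count}, and the formula for the intersection complex is in \S\ref{sec:IC}. In \S\ref{sec:final} we prove the main results, recover the quiver formula, and work out an example.

\section{Flats and flows}\label{sec:comb}

We set up an incidence algebra in \S\ref{sec:faces}--\S\ref{sec:incidence}, prove the flow identity in \S\ref{sec:flows}, and define the coefficients $S$ in \S\ref{sec:S}.

From now on $G$ may be disconnected, $W=N_G(T)/T$, and $L_F$ is the centralizer of $T_F$ in the identity component of $G$. A \emph{stability parameter} is a $W$-invariant element of $(\ft/F_0)^*$. If $w$ preserves $F$, we can replace $G$ by the group generated by $L_F$ and a lift of $w$, and $V$ by $V^F$. The smallest flat then becomes $F$. So our statements about stability parameters also apply to elements of $(\ft/F)^*$ invariant under $W_F$ and $w$, such as $\eta_F$.

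\subsection{Faces}\label{sec:faces}

For $\beta\in\Phi$, let $m(\beta)$ be its multiplicity in $V$ minus its multiplicity in the Lie algebra of $G$. Let $\Phi_F$ be the set of $\beta\in\Phi$ vanishing on $F$. Put $n_F=\dim V^F-\dim L_F/T_F$, and for $F\subset F'$,
\[
\nu(F,F')=\sum_{\beta\in\Phi_F\setminus\Phi_{F'}}m(\beta)=n_F-n_{F'}+\dim F'/F\,.
\]

Fix $w\in W$, and consider only $w$-stable flats. The elements of $\Phi_F$ cut the space $E_F=(\ft/F)^w$ into relatively open cones, called \emph{faces}. The origin is a face, and one-dimensional faces are called \emph{rays}. We write $\sigma\le\tau$ if $\sigma\subset\overline\tau$.

For a face $\sigma$, let $F_\sigma\supset F$ be the smallest flat such that $\sigma\subset F_\sigma/F$. It is $w$-stable, and $(F_\sigma/F)^w$ is the span of $\sigma$. The faces $\tau\ge\sigma$ correspond bijectively to the faces $\tau/\sigma$ of $E_{F_\sigma}$. Define
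\[
J(\sigma)=\sum_{\beta\in\Phi_F}m(\beta)\sgn\beta(\sigma)\,.
\]
The roots cancel in this sum. We have $J(\tau)=J(\sigma)+J(\tau/\sigma)$ and $J(-\sigma)=-J(\sigma)$.

A linear form $\alpha$ is \emph{positive on} $\sigma$ if $\alpha>0$ on $\overline\sigma\setminus\{0\}$. This holds trivially for $\sigma=0$. We use two elementary facts on the Euler characteristic with compact support.
\begin{itemize}
\item[(E1)] If $\sigma$ is a relatively open convex polyhedron and $D$ is a closed half-space, then $\chi_c(\sigma\cap D)$ is $(-1)^{\dim\sigma}$ if $\sigma\subset D$, and $0$ otherwise.
\item[(E2)] A closed convex polyhedral cone has $\chi_c=0$, unless it is a linear subspace.
\end{itemize}
The norm $\|\lambda\|=\sum_{\beta\in\Phi_F}|\beta(\lambda)|$ is linear on faces. Let $C$ be a closed convex union of faces and let $\epsilon>0$ be small. By (E1),
\begin{equation}\label{eq:euler}
\sum_{\substack{\sigma\subset C\\ \alpha\text{ positive on }\sigma}}(-1)^{\dim\sigma}
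=1-\chi\{\lambda\in C: \|\lambda\|=1,\ \alpha(\lambda)\ge\epsilon\}
=\begin{cases}1&\text{if }\alpha\le0\text{ on }C,\\0&\text{otherwise.}\end{cases}
\end{equation}
Indeed, the set in the middle is the link of the convex cone $\{\alpha\ge\epsilon\|\cdot\|\}\cap C$, which contains no line. So it is empty or contractible.

\subsection{The incidence algebra}\label{sec:incidence}

An \emph{incidence function} $c$ assigns to $w\in W$ and $w$-stable flats $F\subset F'$ an element $c_w(F,F')\in\Q(y)$, which depends on $w$ only through its restriction to $F'$. We often omit $w$. The product is $(cc')(F,F'')=\sum_{F'}c(F,F')c'(F',F'')$, and a bar denotes the involution $y\mapsto y^{-1}$.

A \emph{family} $X$ assigns to each pair $(F,w)$ with $wF=F$ an element of a $\C(y)$-vector space, depending only on the coset $wW_F$. Incidence functions act on families by
\begin{equation}\label{eq:action}
(cX)(F,w)=\frac1{|W_F|}\sum_{u\in wW_F}\ \sum_{F'\supset F,\ uF'=F'}c_u(F,F')\,X(F',u)\,.
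\end{equation}
Since $W_{F'}$ is contained in $W_F$ and acts trivially on $F'$, we have $c(c'X)=(cc')X$.

Put $s(F,F')=\dim(F'/F)^w$ and
\[
\delta(F,F')=\det(y^{-1}w-y\mid F'/F)=(-y)^{-\dim F'/F}\det(y^2-w\mid F'/F)\,.
\]
Then $\delta$ is multiplicative along chains, and $\overline{\delta(F,F')}=(-1)^{s(F,F')}\delta(F,F')$. For a function $\varphi$ on faces, define
\[
[\varphi](F,F')=\frac1{\delta(F,F')}\sum_{\sigma\subset E_F,\ F_\sigma=F'}\varphi(\sigma)\,(-y)^{J(\sigma)}\,.
\]
The properties of $J$ and $\delta$ give
\begin{equation}\label{eq:rules}
[\varphi][\psi]=\Big[\tau\mapsto\sum_{\sigma\le\tau}\varphi(\sigma)\psi(\tau/\sigma)\Big]\,,\qquad
\overline{[\varphi]}=\big[\sigma\mapsto(-1)^{\dim\sigma}\varphi(-\sigma)\big]\,.
\end{equation}
Let $z=[1]$. For $\alpha\in E_F^*$, define the row
\[
r^\alpha(F,-)=\big[(-1)^{\dim\sigma}\,\one_{\alpha\text{ positive on }\sigma}\big](F,-)\,.
\]
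For a stability parameter $\theta$, this defines an incidence function $r^\theta$, with the convention that $r^\theta(F,-)=0$ if $\theta|_F\ne0$. From \eqref{eq:rules}, (E2) and \eqref{eq:euler} we obtain
\begin{equation}\label{eq:z}
\overline z\,z=1\,,\qquad (r^\alpha z)(F,-)=[\one_{\alpha\le0\text{ on }\sigma}](F,-)\,.
\end{equation}

\subsection{The discrete attractor flow}\label{sec:flows}

\begin{definition}\label{def:flow}
A collection $\omega_F\in(\ft/F)^*$ is a \emph{small perturbation} if $\omega_F(\lambda)\ne0$ and $\omega_F(\lambda)\eta_F(\lambda)\ge0$ for all $w$, all $w$-stable $F$, and all rays $\lambda$ of $E_F$.

Fix $w$ and a stability parameter $\theta$. A \emph{flow from $\theta$} is a chain $F_0\subset\dots\subset F_k$, with $k\ge0$, such that $F_i=F_{\lambda_i}$ for a ray $\lambda_i$ of $E_{F_{i-1}}$ with
\[
\theta_{i-1}(\lambda_i)>0>\omega_{F_{i-1}}(\lambda_i)\,.
\]
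Here $\theta_i$ is defined by \eqref{eq:flow}. It vanishes on $\lambda_i$, so it lies in $E_{F_i}^*$. The perturbation is \emph{generic} if, for all $w$, all flows and all $i\ge1$, the only rays of $E_{F_{i-1}}$ on which $\theta_i$ vanishes are $\pm\lambda_i$.
\end{definition}

Small generic perturbations exist, simultaneously for any finite set of initial parameters. Indeed, choose the $\omega_F$ in order of increasing $\dim F$. At each step finitely many forms $\alpha=\theta_{i-1}$ occur. We have to avoid the loci $\alpha(\lambda)\omega_F(\lambda')=\alpha(\lambda')\omega_F(\lambda)$ with $\alpha(\lambda)\neq0$ and $\lambda'\ne\pm\lambda$, and these are hyperplanes.

Define incidence functions $r$ by $r(F,-)=r^{\omega_F}(F,-)$, and put
\[
\kappa_w(\lambda)=\frac{(-y)^{-J(\lambda)}-(-y)^{J(\lambda)}}{\delta(F,F_\lambda)}\,,\qquad
\Fl^\theta_w(F_0,F)=\sum_{\text{flows with }F_k=F}\ \prod_{i=1}^k\kappa_w(\lambda_i)\,.
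\]
The second expression depends only on the restriction of $w$ to $F$. If $w$ acts trivially on $F_\lambda$, then $\kappa_w(\lambda)=\kappa(J(\lambda))$.

\begin{proposition}\label{prop:flow}
Let $\omega$ be small and generic, and let $\epsilon>0$ be small. Then
\begin{align}
(r\,r^\theta)(F_0,-)&=r^{\theta+\epsilon\omega_{F_0}}(F_0,-)\,,\label{eq:transitive}\\
r^{\theta+\epsilon\omega_{F_0}}(F_0,-)&=\sum_F\Fl^\theta(F_0,F)\,r(F,-)\,.\label{eq:flowid}
\end{align}
\end{proposition}

\begin{proof}
Since $\theta$ is $w$-invariant, it vanishes on $F_\sigma$ if and only if it vanishes on $\sigma$. It vanishes on $\sigma\le\tau$ and is positive on $\tau/\sigma$ exactly when $\theta\ge0$ on $\tau$ and $\overline\sigma=\overline\tau\cap\ker\theta$. So in \eqref{eq:rules} at most one $\sigma$ contributes to a given $\tau$. It does so exactly when $\theta+\epsilon\omega_{F_0}$ is positive on $\tau$. This proves \eqref{eq:transitive}.

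Next let $\alpha\in E_F^*$ vanish on the rays $\pm\lambda$ and on no other ray. Let $\alpha_\pm$ be nearby forms with $\alpha_+(\lambda)>0>\alpha_-(\lambda)$. The two forms are positive on the same faces $\tau$, except when $\tau\ge\pm\lambda$. For $\tau\ge\lambda$, the form $\alpha_-$ is not positive on $\tau$, and $\alpha_+$ is positive on $\tau$ if and only if $\alpha$ is positive on $\tau/\lambda$. The same holds for $-\lambda$ with the roles exchanged. Hence
\begin{equation}\label{eq:primitive}
r^{\alpha_+}(F,-)-r^{\alpha_-}(F,-)=\kappa_w(\lambda)\,r^\alpha(F_\lambda,-)\,.
\end{equation}

Now follow the half-line $\theta+\R_{>0}\,\omega_{F_0}$. Far away, the row $r^\alpha(F_0,-)$ equals $r(F_0,-)$. The half-line crosses the hyperplanes $\lambda^\perp$ with $\theta(\lambda)>0>\omega_{F_0}(\lambda)$, one at a time by genericity. Each crossing contributes $\kappa_w(\lambda)r^{\theta_1}(F_\lambda,-)$. The form $\theta_1$ vanishes on no ray of $E_{F_\lambda}$, because such a ray comes from a two-dimensional face containing $\lambda$. So we may replace $\theta_1$ by $\theta_1+\epsilon\omega_{F_\lambda}$ and repeat the argument from $F_\lambda$. This proves \eqref{eq:flowid}.
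\end{proof}

\subsection{The multi-cover coefficients}\label{sec:S}

Define
\[
b(F,F')=\frac{(-y)^{\nu(F,F')}}{\delta(F,F')}\,,\qquad R^\theta=b^{-1}r^\theta z\,\overline b\,,\qquad R=R^0=b^{-1}z\,\overline b\,.
\]

\begin{lemma}\label{lem:laurent}
For every stability parameter $\theta$, the values of $R^\theta$ lie in $\Z[y^{\pm1}]$.
\end{lemma}

\begin{proof}
Let $F\subset F'$ with $\theta|_F=0$, the other rows being zero. Let $\mu$ be the M\"obius function of the poset of $w$-stable flats, so that $b^{-1}(F,F_1)=\mu(F,F_1)b(F,F_1)$. By \eqref{eq:z},
\[
\delta(F,F')R^\theta(F,F')=(-y)^{\nu(F,F')}\sum_{F_1}\mu(F,F_1)\sum_\sigma(-1)^{\codim\sigma}\prod_{\beta\in\Psi}y^{-2m(\beta)}\,.
\]
Here $F\subset F_1\subset F'$ with $\theta|_{F_1}=0$, the face $\sigma$ of $(F'/F_1)^w$ satisfies $\theta\le0$ on $\sigma$, and $\Psi$ is the set of $\beta\in\Phi_{F_1}\setminus\Phi_{F'}$ with $\beta\le0$ on $\sigma$.

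The set $\Psi$ is a union of $w$-orbits $O$. Write $m(O)=\sum_{\beta\in O}m(\beta)$, a multiple of $|O|$. Expand the product as $\sum_A x_A$, where $A$ runs over the $w$-stable subsets of $\Psi$ and
\[
x_A=\prod_{O\subset A}\big(y^{-2m(O)}-1\big)\,.
\]
For fixed $A$, let $F_A$ be the flat $F'\cap\bigcap_{\beta\in A}\ker\beta$, and let $C_A\subset(F'/F)^w$ be the cone where $\theta$ and all $\beta\in A$ are $\le0$. By (E1), the coefficient of $x_A$ in the double sum is
\[
(-1)^{s(F,F')}\,\chi_c(C_A)\sum_{F\subset F_1\subset F_A,\ \theta|_{F_1}=0}\mu(F,F_1)\,.
\]
If $\theta|_{F_A}\ne0$, then $\theta$ is non-zero on $(F_A/F)^w$. So $C_A$ is not a linear subspace, and $\chi_c(C_A)=0$. If $\theta|_{F_A}=0$, the M\"obius sum vanishes unless $F_A=F$.

When $F_A=F$, the space $(F'/F)^*$ is a quotient of the permutation representation of $w$ on $A$. Hence $\det(y^2-w\mid F'/F)$ divides $\prod_{O\subset A}(y^{2|O|}-1)$, which divides $x_A$ in $\Z[y^{\pm1}]$.
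\end{proof}

\begin{lemma}\label{lem:g}
There is a unique incidence function $g$ with $g(F,F)=1$, with $g(F,F')\in y\Z[y]$ for $F\ne F'$, and with $\overline g=gR$.
\end{lemma}

\begin{proof}
This is the usual Kazhdan--Lusztig recursion. We must solve
\[
\overline g(F,F')-g(F,F')=\sum_{F\subset F''\subsetneq F'}g(F,F'')R(F'',F')\,.
\]
By \eqref{eq:z} we have $R\overline R=1$. By induction on $F'$, this implies that the right-hand side changes sign under $y\mapsto y^{-1}$. It lies in $\Z[y^{\pm1}]$ by Lemma \ref{lem:laurent}, so there is a unique solution in $y\Z[y]$.
\end{proof}

\begin{definition}\label{def:S}
The multi-cover coefficients are the values of $S=r\,b\,g^{-1}$.
\end{definition}

\begin{remark}\label{rem:S}
As $\omega_F$ vanishes on no ray, \eqref{eq:rules} and \eqref{eq:z} give $\overline r=rz$. Hence $\overline S=S$. In practice, one finds $S$ and $g$ together from the factorization $rb=Sg$, which is determined by $\overline S=S$ and the degree condition on $g$.
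\end{remark}

\section{Counting points over finite fields}\label{sec:count}

We introduce twisted forms and their buildings in \S\ref{sec:forms}--\S\ref{sec:building}. In \S\ref{sec:two} we count semistable vectors and closed orbits.

\subsection{Twisted forms}\label{sec:forms}

Let $\theta$ be a stability parameter. We may assume it rational, since only its signs on finitely many rays matter. Let $M^\theta=V\git_\theta G$, and let $\rho\colon M^\theta\to M^0$ be the natural projective map. We use the following results of Luna \cite{Luna2}, for a flat $F$ with $\theta|_F=0$. A vector of $V^F$ is semistable for $L_F$ if and only if it is so for $G$, the same holds for the closedness of its orbit, and $M_F^\theta\to M^\theta$ is finite.

Choose a finite subgroup of $N_G(T)$ mapping onto $W$. We spread out all the data, and specialize to a finite field $k$ of large characteristic over which $T$ is split and this subgroup is rational. The characteristic is taken large enough for Luna's results, including the slice theorem \cite{Luna1}, and for the finitely many constructible complexes below to specialize. Put $y=|k|^{1/2}$. Everything applies equally to finite extensions of $k$.

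For a pair $(F,w)$, twisting Frobenius by a lift of $w$ gives a $k$-form $(H,U)$ of $(L_F/T_F,V^F)$. For $x\in M^\theta(k)$, set
\begin{align*}
N^\theta(F,w)(x)&=(-y)^{-n_F}\,|H(k)|^{-1}\,\#\{\text{semistable }v\in U(k)\text{ over }x\}\,,\\
B^\theta(F,w)(x)&=(-y)^{-n_F}\,|H(k)|^{-1}\,\#\{\text{stable }v\in U(k)\text{ over }x\}\,.
\end{align*}
Both are defined to be zero if $\theta|_F\ne0$. By Lang's theorem they depend only on $wW_F$, and $(-y)^{n_F}B^\theta(F,w)$ counts the $k$-points of the stable quotient over $x$.

We recall some facts from \cite[\S3.3--3.4]{Car}. The maximal tori of $H$ defined over $k$ are, up to conjugacy, the twists $T_u$ of $T/T_F$ by $u\in wW_F$. For every conjugation invariant function $h$ on these tori,
\begin{equation}\label{eq:tori}
\frac1{|H(k)|}\sum_{T'\subset H}|T'(k)|\,h(T')=\frac1{|W_F|}\sum_{u\in wW_F}h(T_u)\,.
\end{equation}
The subtorus of $T_u$ attached to a $u$-stable flat $F'$ has $\det(y^2-u\mid F'/F)$ rational points. For any connected reductive $k$-group $H'$ with $d$ positive roots and split rank $\rk_kH'$, we have
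\begin{equation}\label{eq:steinberg}
e(H'):=(-1)^{\rk_kH'}\,y^{2d}=\sum_{T'\subset H'}(-1)^{\rk_kT'}\,.
\end{equation}
The sums over $T'$ run over the maximal tori defined over $k$.

\subsection{The building}\label{sec:building}

Let $\fB(H)$ be the cone over the spherical building of $H$ \cite{CLT}. Its points are the real cocharacters $\lambda$ defined over $k$, up to conjugation by $k$-points of the unipotent radical of the parabolic subgroup $P_\lambda$. It is a finite union of apartments, and any two points lie in a common apartment, so segments are well defined. The building of a connected reductive subgroup $H'$ embeds in $\fB(H)$. The Solomon--Tits theorem gives $\chi_c(\fB(H'))=e(H')$.

The set $\Phi_F$ subdivides $\fB(H)$ into faces. A face $\sigma$ can be represented in a rational maximal torus $T'$ if and only if $T'\subset P_\sigma$. For $T'=T_u$, the faces obtained in this way are those of $(\ft/F)^u$.

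For $v\in U(k)$, let $C_v\subset\fB(H)$ be the set of $\lambda$ such that $\lim_{a\to0}\lambda(a)v$ exists. It is a closed convex union of faces.

\begin{lemma}\label{lem:sum}
Let $\varphi$ be an $H(k)$-invariant function on the faces of $\fB(H)$, supported on faces where $\theta$ vanishes. Then
\[
\frac{(-y)^{-n_F}}{|H(k)|}\sum_v\ \sum_{\sigma\subset C_v}\varphi(\sigma)=\big([\varphi]N^\theta\big)(F,w)(x)\,,
\]
where $v$ runs over the semistable vectors of $U(k)$ over $x$.
\end{lemma}

\begin{proof}
We exchange the sums. Applying \eqref{eq:tori} to the Levi subgroups of $P_\sigma$ gives
\[
1=\sum_{T'\subset P_\sigma}|T'(k)|/|P_\sigma(k)|\,.
\]
Insert this identity and use \eqref{eq:tori} for $H$. The left-hand side becomes the average over $u\in wW_F$ of
\[
(-y)^{-n_F}\sum_{\sigma\subset(\ft/F)^u}\varphi(\sigma)\,\frac{\#\{\text{semistable }v\in U^{\sigma\ge0}(k)\text{ over }x\}}{|P_\sigma(k)|}\,.
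\]
Since $\theta$ vanishes on $\sigma$, a vector of $U^{\sigma\ge0}$ is semistable if and only if its limit in $U^\sigma$ is, and both have the same image in $M^\theta$. Let $m_\pm$ be the sum of the $m(\beta)$ over $\beta\in\Phi_F$ with $\pm\beta>0$ on $\sigma$. The fraction equals
\[
\frac{y^{2m_+}\,(-y)^{n_{F_\sigma}}}{\det(y^2-u\mid F_\sigma/F)}\,N^\theta(F_\sigma,u)(x)\,.
\]
Finally $n_F-n_{F_\sigma}=m_++m_--\dim F_\sigma/F$ and $J(\sigma)=m_+-m_-$. So the coefficient of $\varphi(\sigma)N^\theta(F_\sigma,u)(x)$ is $(-y)^{J(\sigma)}/\delta(F,F_\sigma)$.
\end{proof}

\subsection{Semistable vectors and closed orbits}\label{sec:two}

We use Kempf's theorem \cite{Kem} in the following form. If the orbit closure of a $k$-point of an affine $H$-variety meets a closed invariant $k$-subvariety, then some cocharacter defined over $k$ drives the point into this subvariety. We apply it to $(v,1)\in U\times\mathbb A^1$, where $H$ acts on $\mathbb A^1$ by a positive multiple of $\theta$.

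\begin{proposition}\label{prop:HN}
As functions on $M^0(k)$, we have $\rho_*N^\theta=r^\theta N^0$.
\end{proposition}

\begin{proof}
By Kempf's theorem, $v$ is $\theta$-semistable if and only if $\theta\le0$ on $C_v$. The proof of \eqref{eq:euler} applies to $C_v$, since it uses only convexity. So the indicator function of semistability is $\sum_{\sigma\subset C_v}(-1)^{\dim\sigma}\one_{\theta\text{ positive on }\sigma}$. Apply Lemma \ref{lem:sum} for the stability parameter $0$.
\end{proof}

For $x\in M^\theta(k)$, let $O_x\subset U$ be the union of the finitely many orbits over $x$ which are closed in the semistable locus. The stabilizers $H_v$ of their points are reductive.

\begin{proposition}\label{prop:closed}
We have $\overline zN^\theta=\overline bB^\theta$. For $\theta|_F=0$, the common value at $(F,w)$ and $x$ is
\begin{equation}\label{eq:closed}
\frac{(-y)^{-n_F}}{|H(k)|}\sum_{v\in O_x(k)}e(H_v^\circ)\,.
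\end{equation}
\end{proposition}

\begin{proof}
For $v$ semistable, $\theta\le0$ on $C_v$. So $C=C_v\cap\{\theta=0\}$ is a closed convex union of faces. We claim that $\chi_c(C)$ is $e(H_v^\circ)$ if $v\in O_x$, and $0$ otherwise.

Suppose that the orbit of $v$ is not closed. Kempf's theorem gives $\lambda_0\in C$ whose limit lies outside the orbit. No point of $C$ is opposite to $\lambda_0$. Otherwise a conjugate of $\lambda_0$ by the unipotent radical of $P_{\lambda_0}$ would fix $v$, and the limit would lie in the orbit. So $C\setminus\{0\}$ is star-shaped around $\lambda_0$. The link of $C$ is contractible, and $\chi_c(C)=0$.

Suppose that the orbit is closed, and let $\lambda\in C$ be a cocharacter. Its limit $v'$ lies in the orbit. By \cite[Theorem 3.3]{BMRT} over $\overline k$, we have $v'=pv$ with $p$ in the unipotent radical of $P_\lambda$. The stabilizer of $v'$ in this radical is contracted by $\lambda$, hence connected, so $p$ can be chosen over $k$ by Lang's theorem. Then $p^{-1}\lambda p$ fixes $v$. Thus $C=\fB(H_v^\circ)$, and the claim follows.

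By Lemma \ref{lem:sum} with $\varphi(\sigma)=(-1)^{\dim\sigma}\one_{\theta|_\sigma=0}$, the claim shows that $\overline zN^\theta$ is given by \eqref{eq:closed}.

By \eqref{eq:steinberg}, the sum in \eqref{eq:closed} counts, with sign $(-1)^{\rk_kZ}$, the pairs $(v,Z)$ where $v\in O_x(k)$ and $Z$ is a rational maximal torus of $H_v$. By Luna's results, these are the pairs where $Z\subset H$ is a rational torus and $v\in U^Z(k)$ lies over $x$ and is stable for $Z_H(Z)/Z$. In any maximal torus of $H$ containing it, such a $Z$ is attached to a flat. Indeed, the torus of the smallest flat containing it also fixes $v$.

Insert $1=\sum_{T'\supset Z}|T'(k)|/|Z_H(Z)(k)|$ and apply \eqref{eq:tori}. Then \eqref{eq:closed} becomes the average over $u\in wW_F$ of
\[
\sum_{F'}\frac{(-1)^{s(F,F')}(-y)^{n_{F'}-n_F}}{\det(y^2-u\mid F'/F)}\,B^\theta(F',u)(x)\,.
\]
The coefficient is $\overline b_u(F,F')$.
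\end{proof}

\section{The intersection complex}\label{sec:IC}

We lift the point counts to sheaves in \S\ref{sec:K}, and deduce the formula for the intersection complex in \S\ref{sec:KL}.

\subsection{Verdier duality}\label{sec:K}

Fix $\overline\Q_\ell\simeq\C$. For a $k$-variety $M$, let $K(M)$ be the $\C(y)$-vector space with basis the simple perverse sheaves on $M_{\overline k}$. A mixed complex $E$ on $M$ has a class
\[
[E]=\sum_{i,j}(-1)^iy^j\,[\mathrm{Gr}^W_j\,{}^p\mathcal H^iE]\in K(M)\,.
\]
By purity, this is compatible with proper direct images \cite{BBD}. A linear relation between classes holds as soon as it holds between the trace functions over all finite extensions $k'$ of $k$, with $y=|k'|^{1/2}$ \cite[Th\'eor\`eme 1.1.2]{Lau}.

If $w$ is an automorphism of $E$ of finite order, put $\tr(w|E)=\sum_\zeta\zeta\,[E_\zeta]$, where the $E_\zeta$ are the eigenspaces. Let $X\mapsto\overline X$ be the involution of $K(M)$ which acts by Verdier duality on the basis, by $y\mapsto y^{-1}$, and by complex conjugation on constants. It sends $\tr(w|E)$ to $\tr(w|\mathbb DE)$.

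Let $\theta|_F=0$. Let $\pi$ be the map from the semistable locus of $V^F$ to $M^\theta$. Let $j$ be the inclusion of the stable locus in $M_F^\theta$, and let $i\colon M_F^\theta\to M^\theta$ be the finite map. The functions of \S\ref{sec:forms} are the trace functions of
\[
N^\theta(F,w)=(-y)^{-n_F}\frac{\tr(w|\pi_!\overline\Q_\ell)}{|H|(y^2)}\,,\qquad
B^\theta(F,w)=(-y)^{-n_F}\tr(w|i_*j_!\overline\Q_\ell)\,,
\]
where $|H|$ is the order polynomial of the twisted group. The stable quotient is rationally smooth of dimension $n_F$, and we define
\[
\IC^\theta(F,w)=y^{-n_F}\tr\big(w\,|\,i_*j_{!*}\overline\Q_\ell[n_F]\big)\,.
\]
All three classes are zero by convention if $\theta|_F\ne0$. Propositions \ref{prop:HN} and \ref{prop:closed} now hold in $K(M^0)$ and $K(M^\theta)$.

\begin{proposition}\label{prop:dual}
We have $\overline{N^\theta}=\overline bB^\theta$.
\end{proposition}

\begin{proof}
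For a $k$-variety $Y$, let $p(Y)$ be the alternating trace of Frobenius on $H^*(Y_{\overline k})$. Apply Poincar\'e duality to the semistable locus and to $H$. It shows that the trace function of $\overline{N^\theta}(F,w)$ is that of $\pi_*\overline\Q_\ell$, for the twisted form, multiplied by $(-y)^{-n_F}/p(H)$.

By the slice theorem, near a closed orbit $H/H_v$ the quotient map is \'etale locally $H\times^{H_v}\mathcal N\to\mathcal N\git H_v$, for a representation $\mathcal N$ of $H_v$. Scaling contracts $\mathcal N$ to the origin. So the stalk of $\pi_*\overline\Q_\ell$ at $x$ is $H^*(O_x)$.

For a connected reductive subgroup $H'\subset H$, the Leray spectral sequence gives $p(H/H')=p(H)/p(H')$. The order formula gives $p(H')=|H'(k)|/e(H')$. The trace on the cohomology of a rational orbit $H/H_v$ is the average of the traces for the twisted forms of the Galois cover $H/H_v^\circ$. By Lang's theorem, these forms correspond to the $H(k)$-orbits of rational points $v'$, and have weights $1/|\pi_0(H_{v'})(k)|$. Hence
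\[
\frac{p(O_x)}{p(H)}=\sum_{v'\in O_x(k)/H(k)}\frac{e(H_{v'}^\circ)}{|H_{v'}(k)|}=\frac1{|H(k)|}\sum_{v\in O_x(k)}e(H_v^\circ)\,.
\]
We conclude by Proposition \ref{prop:closed}.
\end{proof}

\subsection{A Kazhdan--Lusztig formula}\label{sec:KL}

\begin{theorem}\label{thm:KL}
For every stability parameter $\theta$, we have in $K(M^\theta)$
\[
\IC^\theta=\overline g\,B^\theta\,,\qquad N^\theta=b\,g^{-1}\,\IC^\theta\,.
\]
\end{theorem}

\begin{proof}
We omit $\theta$. Proposition \ref{prop:dual} gives $N=b\overline B$, and Proposition \ref{prop:closed} gives $N=z\overline bB$. Hence $\overline B=RB$. The family $\overline gB$ is therefore self-dual:
\[
\overline{\overline gB}=g\overline B=gRB=\overline gB\,.
\]
The family $\IC$ is self-dual as well.

The complex $j_!\overline\Q_\ell[n_F]$ has weights $\le n_F$ and lies in non-positive perverse degrees. Its only perverse constituent of weight $n_F$ is the intermediate extension, and all others have smaller weight. So the coefficients of $B-\IC$ lie in $y^{-1}\C[y^{-1}]$. The coefficients of $\IC$ are constants, and $\overline g(F,F')\in y^{-1}\Z[y^{-1}]$ for $F\ne F'$. Hence the coefficients of $\overline gB-\IC$ lie in $y^{-1}\C[y^{-1}]$.

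A self-dual class with this property is zero, so $\IC=\overline gB$. Dualizing gives $\IC=g\overline B$, and then $N=b\overline B=bg^{-1}\IC$.
\end{proof}

\section{The flow tree formula for DT invariants}\label{sec:final}

We return to the complex numbers in \S\ref{sec:DT} and prove the main results in \S\ref{sec:proofs}. Quivers are discussed in \S\ref{sec:quivers}, and binary forms in \S\ref{sec:example}.

\subsection{DT invariants}\label{sec:DT}

The potential $f$ descends to $M^0$, and so to every $M_F^\theta$. Let $\phi_f$ be the vanishing cycle functor on mixed Hodge modules \cite{Sai}, normalized to be exact and to be the identity for $f=0$. Let $I$ be the intersection complex of $M_F^\theta$, shifted so that it extends the constant sheaf $\Q$ on the stable locus. We take $I=0$ if this locus is empty. Following \cite{DM,AB}, we define
\[
\Omega^\theta(F,w)=(-y)^{-n_F}\sum_{i,p,q}(-1)^i\tr\big(w\mid \mathrm{Gr}_{\mathbf F}^p\mathrm{Gr}^{\mathbf W}_{p+q}H^i(M_F^\theta,\phi_fI)\big)\,y^{p+q}t^{p-q}\,,
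\]
and $\Omega^\theta(F,w)=0$ if $\theta|_F\ne0$. Then \eqref{eq:rational} reads $\Omb^\theta=S\Omega^\theta$. For disconnected $G$, the invariant of $V\git_\theta G$ is the average of the $\Omega^\theta(F_0,w)$.

\begin{lemma}\label{lem:transfer}
Consider finitely many classes $\IC^\theta(F,w)$, for various $\theta$, $F$, $w$, pushed forward to $M^0$. Any $\C(y)$-linear relation between them in $K(M^0)$ also holds between the invariants $\Omega^\theta(F,w)$.
\end{lemma}

\begin{proof}
Let $E$ be the direct image on $M^0$ of the perverse intersection complex of $M_F^\theta$. It is pure, so the class in question is $\sum_j(-y)^j\tr(w|{}^p\mathcal H^jE)$. By \cite[\S6.1]{BBD}, the relation holds between the corresponding classes of perverse sheaves on the complex variety $M^0$.

Over $\C$, the complex $E$ is a direct sum of shifts of pure Hodge modules. We claim that its stalks are of Hodge--Tate type. Let $\mathfrak M$ be the stack of semistable vectors in $V^F$ modulo $L_F/T_F$. By the decomposition theorem for good moduli morphisms \cite{Kin}, the direct image of $\Q_{\mathfrak M}$ on $M_F^\theta$ is pure, and so contains $I$ as a direct summand. By the slice theorem and contraction, the stalks of its direct image on $M_F^0$ are of the form $H^*_{H'}(\mathcal N^{ss})$, for representations $\mathcal N$ of reductive groups $H'$. By Kirwan surjectivity \cite{Kir1} these are quotients of $H^*(BH')$, which proves the claim.

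Each simple summand of $E$ is therefore the intermediate extension of a variation of Hodge structure of some type $(p,p)$. Such Hodge modules, and the morphisms between them, are determined up to Tate twist by the underlying perverse sheaves. So the relation holds for Hodge modules, after extending the coefficients to $\C$. It remains to apply $\phi_f$, which commutes with proper direct images, and to take Hodge polynomials.
\end{proof}

\subsection{Proofs of the main results}\label{sec:proofs}

\begin{theorem}\label{thm:twisted}
Let $G$ be any complex reductive group. For every stability parameter $\theta$, every small generic perturbation $\omega$ and every $w\in W$,
\[
\Omb^\theta(F_0,w)=\frac1{|W_{F_0}|}\sum_{u\in wW_{F_0}}\ \sum_{F:\,uF=F}\Fl^\theta_u(F_0,F)\,\Omb^*(F,u)\,.
\]
The same holds with $F_0$ replaced by any $w$-stable flat $F'$, for $\theta\in(\ft/F')^*$ invariant under $W_{F'}$ and $w$.
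\end{theorem}

\begin{proof}
By Theorem \ref{thm:KL} and Proposition \ref{prop:HN},
\begin{equation}\label{eq:key}
\rho_*(S\,\IC^\theta)=\rho_*(rN^\theta)=r\,r^\theta N^0\,.
\end{equation}
Apply this at a pair $(F,u)$, with the parameter $\eta_F$. Since $\omega$ is small, $\eta_F+\epsilon\omega_F$ and $\omega_F$ have the same signs on all rays. So by \eqref{eq:transitive}, the direct image of $(S\,\IC^{\eta_F})(F,u)$ on $M^0$ is $(rN^0)(F,u)$.

On the other hand, Proposition \ref{prop:flow} shows that the right-hand side of \eqref{eq:key} at $(F_0,w)$ is $\big(\Fl^\theta(rN^0)\big)(F_0,w)$. This is the required identity with $\IC$ in place of $\Omega$, and we conclude by Lemma \ref{lem:transfer}. The last statement follows by changing the group as at the beginning of \S\ref{sec:comb}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $G$ be connected and $u\in W=W_{F_0}$. The space $\ft^u$ is an intersection of root hyperplanes, hence a flat, so all flows for $u$ stay in $\ft^u$. A flat $F$ lies in $\ft^u$ if and only if $u\in W_F$. Thus $\Fl^\theta_u(F_0,F)$ equals $\Fl_1^\theta(F_0,F)$ if $u\in W_F$, and vanishes otherwise. Now apply Theorem \ref{thm:twisted} with $w=1$.
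\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:integral}]
We have $N^0=z\overline bB^0=z\overline b\,\overline g^{\,-1}\IC^0$. By Theorem \ref{thm:KL} and Proposition \ref{prop:HN},
\[
\rho_*\IC^\theta=g\,b^{-1}r^\theta N^0=D^\theta\,\IC^0\,,\qquad D^\theta:=g\,R^\theta\,\overline g^{\,-1}\,.
\]
By Lemma \ref{lem:laurent}, the values of $D^\theta$ lie in $\Z[y^{\pm1}]$. They do not involve $\omega$ or $f$. Define $D^*$ by $D^*(F,-)=D^{\eta_F}(F,-)$. It is unitriangular, hence invertible over $\Z[y^{\pm1}]$. By Lemma \ref{lem:transfer}, $\Omega^\theta=D^\theta\Omega^0$ and $\Omega^{\eta_F}(F,w)=(D^*\Omega^0)(F,w)$. We can therefore take $C_w^\theta(F)=(D^\theta (D^*)^{-1})_w(F_0,F)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:acyclic}]
Averaging over $W$ gives a central cocharacter $\lambda_0$ which is positive on all weights of $V$. If $V^F\ne0$, then $\eta_F(\lambda_0)>0$, and no vector is $\eta_F$-semistable. If $V^F=0$, then $\eta_F=0$. In this case, for $F'\supset F$, the invariant $\Omega^0(F',u)$ is $1$ if $F'=\ft$ and $0$ otherwise.
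\end{proof}

\begin{remark}
In Theorem \ref{thm:twisted} we used only that $\eta_F$ is invariant under the stabilizer of $F$. Any other choice with this property gives a flow tree formula. For instance, $\eta_F=0$ expresses all DT invariants through those of the affine quotients $M_F^0$.
\end{remark}

\subsection{Quivers}\label{sec:quivers}

Let $V$ be the space of representations of dimension $\gamma$ of a quiver, and let $f$ be the trace of a potential. Let $\Phi$ be the set of all differences of two distinct coordinates on $\ft$. A flat is then a partition of the coordinates into blocks, of dimension vectors $\gamma_1,\dots,\gamma_r$. The numbers $|W_F|/|W|$ for the flats with a given multiset $\{\gamma_i\}$ add up to $1/|\Aut(\{\gamma_i\})|$. A ray $\lambda$ of $\ft/F$ is the indicator function of the first part of a splitting of one block into two parts, of dimension vectors $\gamma'$ and $\gamma''$. We have
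\begin{equation}\label{eq:Jeta}
J(\lambda)=\eta_F(\lambda)=-\langle\gamma',\gamma''\rangle\,.
\end{equation}

Let $\theta$ be generic. If $\theta|_F=0$, the $\gamma_i$ are collinear, so $J$ vanishes on the faces spanning $F/F_0$. These faces are the orderings of the $r$ blocks, and by the cycle lemma $\omega_{F_0}$ is positive on exactly $(r-1)!$ of them. Hence $(rN^\theta)(F_0)/(y^{-1}-y)$ is the term of degree $\gamma$ in the logarithm of the generating series of semistable stacks. By \cite[Theorem 1.1]{MR} and \cite{DM}, $\Omb^\theta(F_0)$ is therefore the invariant \eqref{eq:multicover}.

By \eqref{eq:primitive} and \eqref{eq:Jeta}, the row $r(F,-)$ does not depend on the small perturbation. So we may take it close to a generic invariant perturbation of $\eta_F$. With the Thom--Sebastiani theorem, this gives $\Omb^*(F)=\prod_i\Omb^*_{\gamma_i}$.

Finally, let $\omega_F$ be, on each block, a generic positive multiple of the contraction of the charge of the block with a perturbed skew-symmetric form, as in \cite{AB}. Each block then follows the discrete attractor flow of \cite{AB}. The flows ending at $F$ correspond to the contributing binary trees, with their vertices ordered by the time of splitting. By \eqref{eq:Jeta} the weights agree, and Theorem \ref{thm:main} becomes \eqref{eq:AB}.

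\subsection{An example}\label{sec:example}

Let $G=GL_2$, $V=\mathrm{Sym}^{2e}\C^2$ with $e\ge2$, $f=0$ and $\theta=-\det$. Write $[n]=(y^n-y^{-n})/(y-y^{-1})$. By Corollary \ref{cor:acyclic}, only two flats have a non-zero attractor invariant. They are $\ft$, with $\Omb^*=1$, and the central line, with $\Omb^*=1/(2[2])$.

The flow to the central line has $J=-(2e+1)$. The flows to $\ft$ with non-zero weight pass through the kernels of the $e$ weights lying on one side of $\det$. Their weights are $-[2j]$ for $1\le j\le e$. So
\[
\Omb^\theta(F_0)=\frac{[2e+1]}{2[2]}-\frac12\sum_{j=1}^e[2j]\,.
\]
The only non-zero flat on which $\theta$ vanishes is $F=\ker\det$, and $M_F^\theta$ is a point. By Remark \ref{rem:S}, $S_1(F_0,F)=0$, and $S_u(F_0,F)=(-1)^e/[2]$ for the reflection $u$. Therefore
\[
\Omega^\theta(F_0)=\frac{[2e+1]-(-1)^e}{2[2]}-\frac12\sum_{j=1}^e[2j]\,.
\]
For binary quartics and sextics this is $-[2]$ and $-[4]$, as expected for weighted projective spaces of dimensions $1$ and $3$. For binary octics it gives the intersection Betti numbers $1,1,2,2,1,1$ in even degrees.

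\end{document}
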